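\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fs}{\tilde{\mathcal{F}}^{s}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title[Horospheres without conjugate points need not foliate]{Horospheres of compact manifolds without conjugate points need not foliate the unit tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geodesic flow, conjugate points, Busemann function, horospherical foliation, axiom of asymptoticity, graph manifold}

\begin{abstract}
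Let $n\geq 3$. We construct compact $n$-manifolds without conjugate points whose stable horospherical sets do not form a foliation. Two of these sets meet without being equal, because Busemann's asymptote relation is not symmetric. The metrics are arbitrarily $C^{\infty}$ close to a metric of nonpositive curvature.
\end{abstract}
\maketitle

\section{Introduction}

The geodesic flow of a compact manifold without conjugate points has a natural candidate for a stable foliation. To a unit vector $\theta$ of the universal covering one attaches its horosphere, and the set $\Fs(\theta)$ of inner unit normals to this horosphere. These sets are submanifolds of the expected dimension and they cover the unit tangent bundle. Whether they always form a foliation is a basic question left open by the work of Eberlein \cite{Eb}, Eschenburg \cite{Es} and Pesin \cite{Pe} in the seventies. Before any matter of regularity, one has to know that they form a partition: if $\eta$ is normal to the horosphere of $\theta$, must $\eta$ and $\theta$ define the same horosphere? In the language of Busemann \cite{Bus}, is the asymptote relation an equivalence relation?

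The answer is yes under several additional hypotheses. The sets $\Fs(\theta)$ form a continuous foliation for compact surfaces, as a consequence of the work of Morse \cite{Mo} and Green \cite{Gr}. The same is true for manifolds without focal points \cite{Es,Pe}, for visibility manifolds \cite{Eb}, for tori \cite{He}, and under Pesin's axiom of asymptoticity \cite{Pe}. Ruggiero \cite{Ru} related the continuity of horospheres to the uniform divergence of geodesic rays. We refer to \cite[Section 2]{GR} for an account, and to \cite[Section 7]{BM} for the related problem of defining a sphere at infinity. In the other direction, the surfaces of Ballmann, Brin and Burns \cite{BBB} have discontinuous Green bundles, and those of Burns \cite{Bu} have nonflat strips, but in both cases the horospherical foliations survive. Nonsymmetric asymptote relations occur on noncompact manifolds that are not simply connected, where Busemann functions need not be differentiable \cite{DPS}. We know of no earlier example in the universal covering of a compact manifold without conjugate points.

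Our main result answers the question in the negative in every dimension where it was open.

\begin{theorem}\label{main}
For every $n\geq3$ there are a compact connected $n$-manifold $M$ without boundary and a smooth family of $C^\infty$ metrics $g_\eps$, $0\leq\eps\leq\eps_0$, such that $g_0$ has nonpositive curvature and, for every $\eps>0$:
\begin{enumerate}
\item $(M,g_\eps)$ has no conjugate points;
\item there are $\theta,\eta\in T_1\tilde M$ with $\eta\in\Fs(\theta)$ and $\theta\notin\Fs(\eta)$.
\end{enumerate}
In particular, Busemann's asymptote relation is neither symmetric nor transitive, and the sets $\Fs(\theta)$ do not form a partition of $T_1\tilde M$.
\end{theorem}

Let us explain the mechanism in dimension three. The manifold is made of a block $\Sigma\times S^1$ and two necks $[-3,3]\times T^2$, each of which exchanges the fiber with a boundary direction of $\Sigma$. A geodesic can stay in a neck for a long time, and it then follows an almost straight line of the torus. The first neck acts as a prism: two parallel geodesics that cross it slowly come out farther apart by a factor $\Lambda>1$, with the same momenta. We measure the offset between two geodesics in units that grow by $\Lambda$ at each crossing. In these units, a geodesic can gain offset only by changing its initial direction by a definite amount.

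The second neck breaks the symmetry. A geodesic reflected by it can lose a large amount of offset through an arbitrarily small change of momentum, but it cannot gain offset in this way. Take a ray $\sigma$ that visits this neck infinitely often, and a point with positive offset from $\sigma$. The segments from this point to $\sigma(t)$ lose their offset only near their far end, so their limit $\gamma$ never approaches $\sigma$. The segments from $\sigma(0)$ to $\gamma(t)$ have to gain offset, so their limit is not $\sigma$.

The construction borrows two ideas. Necks whose inverse metric is concave were used by OpenAI \cite{OAI} to produce a $3$-manifold without conjugate points that carries no metric of nonpositive curvature. Our necks are diagonal versions of those, and we follow \cite{OAI} in splitting the index form according to whether a geodesic crosses a neck or turns back. We give a complete proof, with a different treatment of the second case, since our profiles differ and we also need a convexity statement. The study of geodesics in graph manifolds through the sequence of tori they visit is due to Croke and Kleiner \cite{CK}, in nonpositive curvature.

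Section 2 recalls the definitions. We build the metrics in Section 3 and show in Section 4 that they have no conjugate points. Section 5 describes long visits to each neck. In Section 6 we compare geodesics with the same itinerary and construct $\sigma$. Theorem \ref{main} is proved in Section 7.

The same pair of geodesics shows that other common hypotheses of the theory, used for instance in \cite{Pe,RR}, are not automatic.

\begin{theorem}\label{main2}
For the metrics $g_\eps$, $\eps>0$, of Theorem \ref{main}:
\begin{enumerate}
\item the Busemann function $b^\theta$ does not depend continuously on $\theta$, even for pointwise convergence;
\item some geodesic ray has a Busemann asymptote at infinite Hausdorff distance from it. Hence the axiom of asymptoticity fails and $\tilde M$ is not quasi-convex.
\end{enumerate}
\end{theorem}

A family of sets can be discontinuous, or have diverging orbits in its members, and still be a partition. So Theorem \ref{main} does not follow from these two statements. Our examples contain essential tori and are not real analytic. We do not know what happens for analytic metrics or for Gromov hyperbolic fundamental groups.

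\section{Preliminaries}

In this section $(M,g)$ is a compact $C^\infty$ manifold without conjugate points. Two points of the universal covering $\tilde M$ are joined by a unique geodesic, which is minimizing and depends smoothly on its distinct endpoints. Geodesics have unit speed, and $\gamma_\theta$ is the geodesic with initial vector $\theta\in T_1\tilde M$.

\subsection{Busemann functions and stable sets}

\begin{definition}
The \emph{Busemann function} of $\theta\in T_1\tilde M$, or of the ray $\gamma_\theta$, is
$$b^\theta(z)=\lim_{t\to+\infty}\big(d(z,\gamma_\theta(t))-t\big).$$
\end{definition}

\begin{theorem}[Eschenburg \cite{Es}, Pesin \cite{Pe}]\label{standard}
The function $b^\theta$ is $C^1$ and its gradient has norm one. The integral curves of $-\nabla b^\theta$ are complete geodesics. For every $z\in\tilde M$, the segments from $z$ to $\gamma_\theta(t)$ converge, as $t\to+\infty$, to the integral curve issuing from $z$.
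\end{theorem}

\begin{definition}
These integral curves are the \emph{Busemann asymptotes} of $\gamma_\theta$. The \emph{stable set} of $\theta$ is
$$\Fs(\theta)=\{-\nabla b^\theta(z)\ :\ b^\theta(z)=0\}\subset T_1\tilde M .$$
\end{definition}

Note that $\theta\in\Fs(\theta)$. Unstable sets are obtained by reversing all vectors, so our results have unstable counterparts.

\subsection{Quasi-convexity and asymptoticity}

\begin{definition}
The space $\tilde M$ is \emph{quasi-convex} if there are constants $K_0,C_0$ such that the Hausdorff distance between any two segments $[z_1,z_2]$ and $[z_1',z_2']$ is at most $K_0\max_i d(z_i,z_i')+C_0$.
\end{definition}

By Theorem \ref{standard}, quasi-convexity implies that a ray and each of its Busemann asymptotes are at finite Hausdorff distance. This last property is also a particular case of the axiom of asymptoticity \cite[Definition 5.1]{Pe}.

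\section{A family of metrics on a graph manifold}

We now construct the three-dimensional examples.

\subsection{The two necks}

We use pairs of smooth convex functions $\alpha,\beta:\R\to[0,\infty)$ such that
$$\alpha=0\ \text{on }(-\infty,-2],\quad \alpha'>0\ \text{on }(-2,\infty),\qquad
\beta=0\ \text{on }[2,\infty),\quad \beta'<0\ \text{on }(-\infty,2).$$
We fix one pair of each of the following types. They are obtained by integrating suitable bump functions twice.
\begin{itemize}
\item[I.] $\alpha(0)=2$, $\beta(0)=1$, $\alpha'(0)=2$, $\beta'(0)=-2$ and $\alpha''(0)>0$.
\item[II.] $\beta(r)=\alpha(-r)$, $\alpha(r)=r+\frac32$ for $r\geq-1$, and $\alpha''>0$ on $(-2,-1)$.
\end{itemize}
In both cases $\min(\alpha+\beta)=3$. For type I the minimum is nondegenerate and is attained only at $0$. For type II it is attained exactly on $[-1,1]$.

Put $A=1-\eps\alpha$ and $B=1-\eps\beta$, with $\eps$ so small that $A,B\geq0.9$ on $[-5,5]$ for both types. The functions $A$ and $B$ are concave. The \emph{neck} of type I or II is $[-3,3]\times(\R/\tau\Z)^2$ with the metric
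\begin{equation}\label{neck}
dr^2+\frac{dx^2}{A(r)}+\frac{dy^2}{B(r)} .
\end{equation}
The period $\tau$ is chosen below. We call $r=-3$ the left side of the neck and $r=3$ the right side.

\subsection{The block and the gluing}

In the upper half-plane let $U_\infty=\{\operatorname{Im}z\geq H\}$, with $H=10$. Its images under $PSL(2,\Z)$ are disjoint horoballs $U_\xi$, $\xi\in\mathbb Q\cup\{\infty\}$. Two of them are \emph{adjacent} if they are the image of the pair $U_\infty,U_0$. The horoballs adjacent to $U_\infty$ are the $U_j$, $j\in\Z$.

A geodesic segment joining $\partial U_\infty$ to $\partial U_0$ outside these two horoballs descends from height $H$ to the disc $|z|\leq1/H$. So its initial point satisfies $|\operatorname{Re}z|\leq 2H$ and is within distance $2$ of the imaginary axis. The same holds for the final point, by the symmetry $z\mapsto-1/z$, and then for the whole segment, by convexity. Every other horoball is at distance at least $\log 2H>2$ from this axis. Therefore:
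\begin{itemize}
\item[$(*)$] The segments that join two given adjacent horoballs, outside both of them, lie in a compact set which misses all the other horoballs.
\end{itemize}

The quotient of the half-plane by the principal congruence subgroup of level $3$ is a sphere with four cusps, represented by $\infty,0,1,2$. The cusp of $U_j$ depends only on $j$ modulo $3$. Removing the open horoballs leaves a compact surface bounded by four horocycles of length $3/H$. We label them $\mathrm I^-,\mathrm I^+,\mathrm{II}^-,\mathrm{II}^+$.

Let $\tau=3/(2H)$. Fix a smooth function $f_0$ on $[-6,\infty)$ which equals $2e^{-(r+6)}$ near $-6$, equals $1$ on $[-4,\infty)$, and has $f_0''>0$ on $[-6,-4)$. Fix a smooth function $\chi$ which vanishes for $r\leq-5$ and equals $1$ for $r\geq-9/2$. To each horocycle we attach the cylinder $[-6,-3]\times\R/\tau\Z$ with the metric
$$dr^2+f(r)^2dy^2,\qquad f=f_0+\chi\cdot(G^{-1/2}-1).$$
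Here $G(r)=B(r)$ for the labels $\mathrm I^-,\mathrm{II}^-$ and $G(r)=A(-r)$ for the labels $\mathrm I^+,\mathrm{II}^+$, with $A,B$ of the indicated type. Since $G$ is concave, $G^{-1/2}$ is convex. Since $f_0''>0$ on $[-5,-9/2]$, the function $f$ is convex for $\eps\leq\eps_0$ small. For $\eps>0$ we have $f'(-3)<0$, so $f'<0$ on $[-6,-3]$.

We obtain a compact surface $\Sigma$ of nonpositive curvature. The \emph{block} is the Riemannian product $\Sigma\times\R/\tau\Z$, and its circle factors are the \emph{fibers}. Glue the left side of neck I to the torus $\mathrm I^-$, with $x$ as fiber coordinate, and its right side to $\mathrm I^+$, with $y$ as fiber coordinate. Glue neck II to $\mathrm{II}^\pm$ in the same way. The metrics match smoothly, because $A=1$ for $r\leq-2$ and $B=1$ for $r\geq2$. This defines the compact $3$-manifold $(M,g_\eps)$. For $\eps=0$ the necks are flat, so $g_0$ has nonpositive curvature.

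From now on $\eps\in(0,\eps_0]$ is fixed and we work in $\tilde M$. The boundary tori are $\pi_1$-injective, so $\tilde M$ is a union of blocks $\tilde\Sigma\times\R$ and necks $[-3,3]\times\R^2$, for which we keep the same names. On a boundary plane of a block, one of the coordinates $x,y$ is the fiber coordinate. We call the other one \emph{horizontal}.

\subsection{Bridges}

The surface $\tilde\Sigma$ consists of a hyperbolic part and of one strip $[-6,-3]\times\R$ for each horoball. Each strip contains one boundary line of $\tilde\Sigma$. Boundary lines inherit the labels and the adjacency relation.

\begin{definition}
Let $\ell,\ell'$ be adjacent boundary lines. A \emph{bridge} from $\ell$ to $\ell'$ is a geodesic segment of $\tilde\Sigma$ which starts on $\ell$, crosses the strip of $\ell$, runs in the hyperbolic part without meeting another strip, and crosses the strip of $\ell'$ to end on $\ell'$. A geodesic segment of a block which projects to a bridge is also called a bridge.
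\end{definition}

\begin{lemma}\label{bridges}
There are constants $L<L'$ with the following properties.
\begin{enumerate}
\item The bridges of $\tilde\Sigma$ from $\ell$ to $\ell'$ form a compact family and have length at most $L$. Their initial points differ by at most $L$ in the coordinate of $\ell$, and likewise for their final points. If such a bridge reaches $\ell'$ transversally, every geodesic leaving $\ell$ with a nearby initial vector begins with a bridge to $\ell'$.
\item Consider a continuous family of geodesics leaving $\ell$, indexed by a compact interval, whose initial points cover an arc of coordinate length $L'$. Choose a label other than that of $\ell$. Then there are a line $\ell'$ with this label, adjacent to $\ell$, and a compact subinterval on which all the geodesics begin with a bridge to $\ell'$. This bridge reaches $\ell'$ orthogonally at one end of the subinterval, tangentially at the other end, and transversally in between.
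\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic leaving $\ell$ has Clairaut constant $c$ with $|c|\leq f(-3)$, and $\dot r^2=1-c^2/f^2$. Since $f(r)\geq f(-3)+|f'(-3)|(-3-r)$, it crosses the strip in bounded time and enters the hyperbolic part transversally. Together with $(*)$, this gives (1).

For (2), let $\ell$ correspond to $U_\infty$. Prolong each geodesic, after it leaves the strip, as a geodesic of the half-plane. Its endpoint on $\R$ varies continuously and is within $H$ of the real part of the exit point. If $L'$ is large, these endpoints cover an interval of length $3$. So one of them is an integer $j$ with the required label. Let $\ell'$ be the line of $U_j$. By $(*)$ the corresponding geodesic begins with a bridge to $\ell'$, which arrives orthogonally.

By (1), the set of parameters giving a bridge to $\ell'$ is closed, is a neighborhood of each parameter with transversal arrival, and is not the whole interval. Moving away from the orthogonal parameter in a suitable direction, we therefore reach a first parameter with tangential arrival.
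\end{proof}

\section{Absence of conjugate points and convexity along the fibers}

This section proves the following statement.

\begin{proposition}\label{ncp}
The metric $g_\eps$ has no conjugate points. Moreover, let $s\mapsto z_s$ be a unit speed fiber in a boundary plane of a block, and let $z'$ be a point not on this fiber. Let $p(s)$ be the component along $\dot z_s$ of the initial vector of the segment from $z_s$ to $z'$. Then $p(s)$ is nonincreasing.
\end{proposition}

\subsection{Geodesics in a neck}

Along a geodesic of \eqref{neck}, the \emph{momenta} $p=\dot x/A$ and $q=\dot y/B$ are constant, and
\begin{equation}\label{eqs}
\dot r^2=1-w(r),\qquad \ddot r=-\tfrac12w'(r),\qquad\text{where } w=Ap^2+Bq^2 .
\end{equation}
The function $w$ is concave. The momentum $p$ is also the constant fiber component of the velocity in the block on the left, and $q$ plays this role on the right.

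A \emph{passage} is a maximal piece of a geodesic inside an open neck, together with its endpoints. If $\dot r$ and $w'$ vanish at the same time, then $r$ is constant. If $\dot r$ never vanishes, the passage is \emph{monotone}. In the remaining case there is a turning point $r_*$ with $w'(r_*)\neq0$, and the passage is \emph{reflected}. Suppose that $w'(r_*)>0$. Then $q\neq0$, $r_*<2$, and $w'\geq w'(r_*)$ on $[-3,r_*]$. So the passage comes from the left side and returns to it. The case $w'(r_*)<0$ is symmetric.

The endpoints of a passage are transversal to the boundary. Indeed, if $\dot r=0$ at $r=-3$, then either $q=0$ and the geodesic is a fiber, or $\ddot r=-\frac12B'q^2<0$ and it does not enter the neck.

\begin{lemma}\label{jacobi}
Consider a passage reflected to the left, with momenta $p,q$, and put $\varphi=1-Ap^2$. At every value of $r$ taken by the passage, $\varphi>0$ and the metric $\varphi\cdot(dr^2+dy^2/B)$ has nonpositive curvature.
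\end{lemma}

\begin{proof}
At these values, $\dot r^2\geq0$ gives $\varphi\geq Bq^2>0$, and $w'>0$ gives $0\leq\varphi'<B'q^2$. So $u=\varphi'/\varphi$ and $v=B'/B$ satisfy $0\leq u<v$. The metric is $d\rho^2+F^2dy^2$, with $d\rho=\sqrt\varphi\,dr$ and $F=\sqrt{\varphi/B}$. We have $F_\rho=(u-v)/(2\sqrt B)$, hence
$$4\sqrt B\;\partial_rF_\rho=2\frac{\varphi''}{\varphi}-2\frac{B''}{B}+2(v^2-u^2)+v(v-u)\geq0 .$$
The curvature is $-F_{\rho\rho}/F\leq0$.
\end{proof}

\subsection{The index form}

\begin{lemma}\label{index}
Let $c:[0,T]\to\tilde M$ be a geodesic and $J$ a smooth field along $c$ with $J(T)=0$. Suppose that $J(0)=0$, or that $c(0)$ lies on a boundary plane of a block and $J(0)$ is tangent to the fiber of this block. Then the index form is nonnegative on the normal component $J^\perp$.
\end{lemma}

\begin{proof}
By continuity we may perturb $\dot c(0)$, keeping $c(0)$ and $J(0)$. So we assume that $c$ is not contained in a fiber of a block or in a plane $r=\mathrm{const}$ of a neck.

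Cut $[0,T]$ at the endpoints of the monotone passages of the complete geodesic. There are finitely many cuts, all transversal. After adding to $J$ a multiple of $\dot c$ vanishing at $0$ and $T$, we may assume that $J$ is tangent to the boundary plane at each cut. Choose a variation $c_s$ of $c$ with field $J$, in which each cut point moves affinely in the coordinates $(x,y)$ of its plane. Let $c_s(T)$ be constant, and let $c_s(0)$ be constant or move uniformly along the fiber, which is a geodesic. The second variation of length is then the index form on $J^\perp$. It suffices to show that the length of each piece has nonnegative second derivative at $s=0$.

Consider first a piece of a monotone passage, with momenta $p,q$. By the Cauchy--Schwarz inequality, the nearby curves satisfy
$$|\dot c_s|\geq p\dot x+q\dot y+\sqrt{1-w(r)}\,|\dot r|,$$
with equality for $s=0$. The values of $r$ at the two ends do not depend on $s$, and $r$ is monotone along $c_s$. So the integral of the right side is an affine function of $s$, and the claim follows.

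Every other piece lies in the union of one block and the necks attached to it, and it enters these necks only in reflected passages. Name the coordinates so that each of these necks is attached by its left side. The union is a product $\hat\Sigma\times\R$ with metric $k+dx^2/A$, where $A=1$ on $\tilde\Sigma$ and $k=dr^2+dy^2/B$ over the necks. The momentum $p=\dot x/A$ is constant along the piece. Let $\bar c_s$ be the projection of $c_s$ to $\hat\Sigma$, and let $k_p=(1-Ap^2)k$, which is a metric near $\bar c_0$. The Cauchy--Schwarz inequality gives
$$\operatorname{length}(c_s)\geq p\,\Delta x(c_s)+\operatorname{length}_{k_p}(\bar c_s),$$
with equality for $s=0$, where $\Delta x$ is the increment of $x$. Applied to variations with fixed endpoints, this shows that $\bar c_0$ is a reparametrized geodesic of $k_p$. For our variation, $\Delta x(c_s)$ is affine in $s$, so it remains to consider the last term.

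The curvature of $k_p$ is nonpositive along $\bar c_0$. This is clear on $\tilde\Sigma$, and is Lemma \ref{jacobi} elsewhere. So the integral term in the second variation formula is nonnegative. An endpoint of $\bar c_s$ is either fixed or moves uniformly along a boundary line of $\tilde\Sigma$. In the second case its acceleration is a nonnegative multiple of $-ff'\partial_r$, so it points towards the neck. At such an endpoint $\bar c_0$ comes from the neck if it is the initial point, and heads into the neck if it is the final point. Both boundary terms are therefore nonnegative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ncp}]
By Lemma \ref{index}, the index form with fixed endpoints is nonnegative on every geodesic segment. So there are no conjugate points. The function $s\mapsto d(z_s,z')$ is then smooth, and its derivative is $-p(s)$. Its second derivative is the index form on the normal part of a Jacobi field as in Lemma \ref{index}, so it is nonnegative.
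\end{proof}

\section{Geodesics that stay a long time in a neck}

We now describe the two kinds of passage that we shall use: crossings of neck I from left to right, and reflections in neck II from the left. We write $T$ for the duration of a passage and $\Delta x,\Delta y$ for the increments of the coordinates. Changing the signs of $x$ and $y$, we assume $p,q\geq0$. Let
$$p_*=(2-3\eps)^{-1/2}<\tfrac34,\qquad m(p,q)=\max_{[-3,3]}w .$$
For both necks $m(p_*,p_*)=1$. Also $m(p,q')-m(p,q)\geq0.9\,(q'^2-q^2)$ when $q'\geq q$. The letters $C,\omega$ and the symbol $O(\cdot)$ refer to positive constants depending only on $g_\eps$.

\subsection{Crossing the first neck}

For neck I put $\Lambda=B(0)/A(0)=(1-\eps)/(1-2\eps)>1$.

\begin{lemma}\label{crossing}
There are $\delta_*\in(0,\frac1{20}]$ and $T_*\geq12$ with the following property. If a geodesic crosses neck I in time $T\geq T_*$, with $p=p_*+\delta$, $|\delta|\leq\delta_*$, and $q=p_*+\delta'$, then
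\begin{gather}
|\delta'+\delta/\Lambda|\leq C(\delta^2+e^{-\omega T}),\label{cross1}\\
|\Delta x-A(0)p_*T|+|\Delta y-B(0)p_*T|\leq C(1+T|\delta|).\label{cross2}
\end{gather}
\end{lemma}

\begin{proof}
The number $\lambda=1-m(p,q)$ is the minimum of $\dot r^2$, so $0<\lambda\leq36/T^2$. Hence $\delta'$ is small if $\delta_*$ is small and $T_*$ is large. Then $w$ has a unique maximum point $r_0=O(|\delta|+|\delta'|)$, which is nondegenerate. The function $m$ is smooth near $(p_*,p_*)$, with gradient $2p_*(A(0),B(0))$ at this point.

By concavity, $|w'(r)|\geq|r-r_0|/C$ on all of $[-3,3]$. So $\dot r^2\geq\lambda+(r-r_0)^2/(2C)$. Integrating $dr/\dot r$ gives $T=O(1+\log(1/\lambda))$, that is, $\lambda=O(e^{-\omega T})$. The implicit function theorem applied to $m(p,q)=1-\lambda$ gives \eqref{cross1}.

Since $0<\dot r\leq1$ and $\ddot r$ changes sign once, $\int|\ddot r|\,dt\leq2$. Therefore $\int|r-r_0|\,dt=O(1)$. Now \eqref{cross2} follows from \eqref{cross1} and from $\Delta x=p\int A\,dt$, $\Delta y=q\int B\,dt$.
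\end{proof}

\subsection{Reflection in the second neck}

For neck II put $\kappa=A(-1)/B(-1)$. The function $A-\kappa B$ is strictly decreasing and vanishes at $-1$. So $e_*=p_*(\kappa B(1)-A(1))$ is positive. The \emph{slip} of a reflected passage is
$$e=\Delta x-\kappa\,\Delta y .$$
The next lemma is the source of the asymmetry.

\begin{lemma}\label{mirror}
Consider a sequence of passages reflected to the left in neck II, with $T\to\infty$ and $p\to p_*$. Then:
\begin{enumerate}
\item $q\to p_*$ and $\limsup e/T\leq0$;
\item if $\limsup T^2(p_*-p)\leq0$, then $e/T\to0$;
\item if $T^2(p_*-p)\to+\infty$, then $e/T\to-e_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to a subsequence, assume that $q\to q_\infty$ and that the images of the measures $dt/T$ under $r$ converge to a probability measure $\nu$. Let $w_\infty=Ap_*^2+Bq_\infty^2$. We have $\int\dot r^2dt\leq\int|\dot r|\,dt\leq12$ and $\int|\ddot r|\,dt\leq2$. By \eqref{eqs}, $w_\infty=1$ and $w_\infty'=0$ on the support of $\nu$. As $w_\infty$ is concave, $m(p_*,q_\infty)=1$. So $q_\infty=p_*$ and $\nu$ is supported in $[-1,1]$. Then
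$$e/T\longrightarrow p_*\int(A-\kappa B)\,d\nu\leq0,$$
which proves (1).

Put $d=1-p^2/p_*^2$ and $\lambda=q^2-p^2$. Then $w=(A+B)p^2+B\lambda$. Recall that $A+B\leq p_*^{-2}$, with equality on $[-1,1]$.

Suppose that a passage goes beyond $r=-1$. Then $B'(-1)\lambda=w'(-1)>0$, so $\lambda>0$. On $[-1,1]$ we get $\dot r^2=d-B\lambda\leq d$. Under the hypothesis of (2), $T^2\max(d,0)\to0$. Hence $\limsup\max r\leq-1$, and $\nu$ is the point mass at $-1$. This proves (2).

Under the hypothesis of (3), $T^2d\to+\infty$. At the turning point, $B\lambda=1-(A+B)p^2\geq d$, so $\lambda\geq d$. For $r\leq1$ we have $(A+B)'\geq0$ and $B'=\eps$, so $\ddot r\leq-\eps d/2$. The time spent in $\{r\leq1\}$ is thus at most $8/\sqrt{\eps d}$, which is $o(T)$. So $\nu$ is the point mass at $1$. This proves (3).
\end{proof}

\subsection{Prescribing the duration}

\begin{lemma}\label{shoot}
Consider a continuous family of unit vectors based on the left side of a neck, indexed by $u\in[0,1]$, with $|p-p_*|\leq\delta_*$. Suppose that they point into the neck for $u<1$, that $q=0$ for $u=0$, and that the vector is tangent to the boundary for $u=1$. Let $T_0\geq12$. Then there is a compact subinterval on which the geodesics cross the neck, with $q\neq0$ and with durations filling exactly $[T_0,2T_0]$. There is another one on which they are reflected, with the same properties.
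\end{lemma}

\begin{proof}
We have $\max w<1$ for $u=0$ and $\max w>1$ for $u=1$. For $0<u<1$, the geodesic crosses the neck if $\max w<1$, is reflected if $\max w>1$, and never leaves the neck if $\max w=1$. Let $u'\leq u''$ be the first and last parameters with $\max w=1$.

On $[0,u')$ the duration is continuous and tends to infinity at $u'$. It is at most $10$ whenever $q=0$, since then $\dot r^2\geq1-p^2\geq0.36$. On $(u'',1)$ the duration is continuous, tends to infinity at $u''$, and tends to $0$ at $1$. The intermediate value theorem concludes.
\end{proof}

\section{Geodesics with a prescribed itinerary}

In this section we follow geodesics through many necks and construct the ray $\sigma$. There are two parameters. The first is a large number $K$. The second, chosen afterwards, is an infinite set $\cS=\{k_1<k_2<\cdots\}$ of positive integers, with $k_1$ even and each $k_{j+1}-k_j$ odd and at least $3$. Define
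$$D_0=1,\qquad D_{k+1}=-\Lambda D_k\ \text{ if }k\notin\cS,\qquad D_{k+1}=D_k\ \text{ if }k\in\cS .$$
Then $|D_k|\geq\Lambda^{k/2}$ for all $k$, and $D_{k_j}=\Lambda^{k_j-j+1}>0$.

\subsection{Admissible segments and their momenta}

\begin{definition}
A geodesic segment is \emph{admissible with $N$ steps} if it consists of passages $P_0,\dots,P_{N-1}$, each joined to the next by a bridge, such that:
\begin{enumerate}
\item $P_k$ crosses a neck of type I from left to right if $k\notin\cS$, and is reflected to the left in a neck of type II if $k\in\cS$;
\item the duration $T_k$ of $P_k$ lies in $[\frac14K|D_k|,\,8K|D_k|]$;
\item the $x$-momentum $p_0$ of $P_0$ satisfies $\big||p_0|-p_*\big|\leq2/K$.
\end{enumerate}
A ray is admissible if it begins with admissible segments with any number of steps.
\end{definition}

We orient the coordinates of each neck so that the momenta of $P_k$ are positive. Let $p_*+\delta_k$ be the fiber momentum in the block preceding $P_k$, and for $k=N$ in the block following $P_{N-1}$. Thus $\delta_{k+1}=\delta_k$ for $k\in\cS$, while for $k\notin\cS$ the pair $\delta_k,\delta_{k+1}$ is the pair $\delta,\delta'$ of Lemma \ref{crossing}. Put $\mu_k=D_k\delta_k$. For $k\in\cS$, let $e_k$ be the slip of $P_k$.

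\begin{lemma}\label{momenta}
There are $C',\omega'>0$ such that the following holds for all large $K$, independently of $\cS$. Let $E_k=C'e^{-\omega'K|D_k|}$. Then $E_0\leq1/(8K)$, and every admissible segment satisfies $|\mu_k|\leq4/K$ and
\begin{equation}\label{mu}
\mu_l=\pi_{kl}\,\mu_k+\rho_{kl},\qquad \tfrac12\leq\pi_{kl}\leq\tfrac32,\quad|\rho_{kl}|\leq E_k\qquad(0\leq k\leq l\leq N).
\end{equation}
In particular $T_k|\delta_k|\leq32$.
\end{lemma}

\begin{proof}
Suppose that $|\mu_i|\leq4/K$ for $i<l$. For $i\in\cS$ we have $\mu_{i+1}=\mu_i$. For $i\notin\cS$, multiplying \eqref{cross1} by $|D_{i+1}|$ gives
$$\mu_{i+1}=(1+u_i)\mu_i+v_i,\qquad u_i=O\Big(\frac1{K|D_i|}\Big),\quad v_i=O\big(|D_i|e^{-\omega K|D_i|/4}\big).$$
The numbers $|D_i|$, $i\notin\cS$, form a geometric progression. So $\sum|u_i|=O(1/K)$ and $\sum_{i\geq k}|v_i|=O(e^{-\omega K|D_k|/8})$. This gives \eqref{mu} for large $K$. Then $|\mu_l|\leq3/K+E_0\leq4/K$, and the induction continues.
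\end{proof}

\subsection{Comparison of two segments}

Two admissible segments $c,\bar c$ with $N$ steps are \emph{parallel} if they start on the same fiber, their passages lie in the same necks of $\tilde M$, and they induce the same orientations of the coordinates. Bars denote the quantities attached to $\bar c$.

Let $X_0$ be the fiber coordinate of the initial point of $c$ minus that of $\bar c$. For $1\leq k\leq N$, let $X_k$ be the same difference at the final points of $P_{k-1}$ and $\bar P_{k-1}$, in the block which they enter. The \emph{offset} of $c$ from $\bar c$ is
$$h_k=X_k/D_k .$$
We say that step $k$ is \emph{closed} if the horizontal coordinates of the final points of $P_k$ and $\bar P_k$ differ by at most $L$. By Lemma \ref{bridges}, every step is closed except possibly the last.

\begin{lemma}\label{compare}
There is $C_2$, independent of $K$ and $\cS$, such that for every closed step $k$:
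\begin{enumerate}
\item if $k\notin\cS$, then $|h_{k+1}-h_k|\leq C_2/|D_k|$ and $|T_k-\bar T_k|\leq C_2(1+|X_k|)$;
\item if $k\in\cS$, then $|h_{k+1}-h_k-(e_k-\bar e_k)/D_k|\leq C_2/D_k$ and $|\Delta y-\Delta\bar y|\leq2L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bridges have fiber momentum at most $0.8$, so their length in $\tilde M$ is at most $2L$. Hence at the initial points of $P_k$ and $\bar P_k$ the coordinates $x$ differ by $X_k+O(1)$. The coordinates $y$ differ by at most $L$.

If $k\notin\cS$, the final points have $x$-difference at most $L$ and $y$-difference $X_{k+1}$. By \eqref{cross2} and Lemma \ref{momenta},
$$A(0)p_*(T_k-\bar T_k)=-X_k+O(1),\qquad B(0)p_*(T_k-\bar T_k)=X_{k+1}+O(1).$$
So $X_{k+1}=-\Lambda X_k+O(1)$, which gives (1).

If $k\in\cS$, the final points have $x$-difference $X_{k+1}$ and $y$-difference at most $L$. So $|\Delta y-\Delta\bar y|\leq2L$ and $e_k-\bar e_k=X_{k+1}-X_k+O(1)$, which gives (2).
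\end{proof}

\subsection{The choice of the parameters}

Put
$$C_1=2+C_2\sum_{k\geq0}\Lambda^{-k/2}.$$
We now fix $K$, large in terms of $C_1,C_2,L',e_*$ and the other constants of the metric. The finitely many inequalities justified below by the size of $K$ involve only these constants, and not $\cS$.

Next we choose $k_1,k_2,\dots$ successively, with $D_{k_1}\geq16K^2$. We take $k=k_j$ so large that the passage $P_k$ of every admissible segment satisfies:
\begin{itemize}
\item[(S1)] $0.89\,p_*T_k\leq\Delta y\leq1.01\,p_*T_k$ and $e_k\leq2^{-j}D_k$;
\item[(S2)] if $\mu_k\geq-4E_k$, then $|e_k|\leq2^{-j}D_k$;
\item[(S3)] if $\mu_k\leq-D_k^{-1/2}$, then $e_k\leq-e_*KD_k/8$.
\end{itemize}
This is possible by the three parts of Lemma \ref{mirror}. Indeed, $\frac14KD_k\leq T_k\leq8KD_k$, $|\delta_k|\leq4/(KD_k)$ and $0.9\leq B\leq1$. As $D_k\to\infty$, the quantity $T_k^2(p_*-p)=-T_k^2\mu_k/D_k$ has nonpositive upper limit in case (S2), and tends to $+\infty$ in case (S3).

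Call an admissible segment or ray \emph{steady} if $|e_{k_j}|\leq2^{-j}D_{k_j}$ for each of its reflections. If $\delta_0=1/K$, then all $\mu_k$ are positive by \eqref{mu}, so the segment is steady by (S2). Summing the estimates of Lemma \ref{compare} and using (S1), we get the following.

\begin{corollary}\label{offset}
Let $c,\bar c$ be parallel, with all steps closed, and let $\bar c$ be steady. Then $h_l\leq h_k+C_1$ for $k\leq l$. If $c$ is also steady, then $|h_l-h_k|\leq C_1$.
\end{corollary}

\subsection{The reference ray}

\begin{proposition}\label{ray}
There is a steady admissible ray $\sigma$ with $\delta_0=1/K$ and with durations in $[K|D_k|,2K|D_k|]$ for all $k$.
\end{proposition}

\begin{proof}
Fix a point on the left side of a neck of type I. Consider the arc of unit vectors at this point with $p=p_*+1/K$, $q\geq0$ and $\dot r\geq0$. We construct nested compact subarcs $I_0\supset I_1\supset\cdots$ such that:
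\begin{itemize}
\item the geodesics of $I_k$ begin with pairwise parallel admissible segments with $k+1$ steps;
\item on $I_k$ we have $T_i\in[K|D_i|,2K|D_i|]$ for $i\leq k$, and $T_k$ takes both extreme values.
\end{itemize}
All these segments are steady, and a vector in $\bigcap I_k$ gives $\sigma$. Lemma \ref{shoot} provides $I_0$.

Given $I_k$, take $c,\bar c$ in it with $T_k=2K|D_k|$ and $\bar T_k=K|D_k|$. Corollary \ref{offset}, applied to the first $k$ steps, gives $|X_k|\leq C_1|D_k|$. Consider the horizontal coordinates of the final points of $P_k$ and $\bar P_k$. If $k\notin\cS$, by \eqref{cross2} they differ by at least
$$\big(A(0)p_*K-C_1\big)|D_k|-O(1).$$
If $k\in\cS$, by (S1) they differ by at least $(1.78-1.01)p_*KD_k-L$. Both numbers exceed $L'$, since $K$ is large.

The passage $P_k$ ends on a line labelled $\mathrm I^+$ or $\mathrm{II}^-$. The next one must start on a line labelled $\mathrm I^-$ or $\mathrm{II}^-$. These two labels are different, because $\cS$ contains no consecutive integers. So Lemma \ref{bridges}(2) gives a subarc whose geodesics continue by a bridge to one fixed neck of the required type, with arrival going from orthogonal to tangential. On this subarc $|\delta_{k+1}|\leq\delta_*$, by Lemma \ref{momenta}. Lemma \ref{shoot}, with $T_0=K|D_{k+1}|$, now provides $I_{k+1}$. The signs of the momenta are constant on $I_{k+1}$, since the momenta do not vanish.
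\end{proof}

\section{The proof of the main theorem and further results: discontinuity and failure of quasi-convexity}

Let $\sigma$ be given by Proposition \ref{ray}, and let $\sigma^N$ consist of its first $N$ steps. Let $z_s$ be the point obtained from $\sigma(0)$ by adding $s$ to the coordinate $x$. From now on all offsets are measured from $\sigma$.

\subsection{Segments that accompany the reference ray}

\begin{definition}
Let $N>k_1$. A \emph{companion} with $N$ steps is an admissible segment parallel to $\sigma^N$, with all steps closed, which starts at a point $z_s$ with $0\leq s\leq3C_1$ and has $h_N\geq0$.
\end{definition}

\begin{lemma}\label{apriori}
Every companion with $N$ steps satisfies:
\begin{enumerate}
\item $|h_k|\leq4C_1$ for $k\leq N$;
\item $\frac12K|D_k|<T_k<4K|D_k|$ for $k<N$;
\item $\mu_k>-D_k^{-1/2}$ for $k\in\cS$, $k<N$;
\item $\delta_0>-1/K$.
\end{enumerate}
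\end{lemma}

\begin{proof}
Since $h_0=s$, Corollary \ref{offset} gives $h_N-C_1\leq h_k\leq s+C_1$. This proves (1).

For $k\notin\cS$, Lemma \ref{compare} gives $|T_k-\bar T_k|\leq C_2(1+4C_1)|D_k|<\frac12K|D_k|$. For $k\in\cS$, the same lemma and (S1) give $\frac12<T_k/\bar T_k<2$. In both cases we used that $K$ is large. This proves (2).

If (3) failed at $k$, then (S3) and Lemma \ref{compare} would give
$$h_{k+1}-h_k\leq-e_*K/8+C_1<-8C_1,$$
because $K$ is large. This contradicts (1).

Finally, if $\delta_0\leq-1/K$, then \eqref{mu} gives $\mu_{k_1}\leq-3/(8K)<-D_{k_1}^{-1/2}$. This contradicts (3).
\end{proof}

\begin{lemma}\label{continuation}
Let $z'$ be the final point of a companion. Let $c_s$ be the segment from $z_s$ to $z'$, and let $p(s)$ be the $x$-momentum of its initial vector. If $p(0)<p_*+2/K$, then $c_s$ is a companion for every $s\in[0,3C_1]$.
\end{lemma}

\begin{proof}
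Let $N$ be the number of steps of the given companion. Let $Z$ be the set of $s\in[0,3C_1]$ for which $c_s$ is a companion with $N$ steps. It is nonempty, by the uniqueness of geodesics. The conditions on the last step and on $h_N$ concern only $z'$.

The set $Z$ is closed. Indeed, the durations lie in compact intervals, the bridges form compact families, and the momenta stay away from zero. By \eqref{eqs}, a limit of crossings or of reflections with these bounds is a passage of the same kind.

The set $Z$ is also open. Let $s\in Z$. By Proposition \ref{ncp}, $p(s)\leq p(0)<p_*+2/K$. By Lemma \ref{apriori}, $p(s)>p_*-1/K$ and the durations are interior to their allowed intervals. All passages, and hence all bridges, have transversal endpoints. So the nearby segments $c_{s'}$ consist of passages and bridges of the same kinds, by Lemma \ref{bridges}(1), and they satisfy the same strict inequalities. Thus $Z=[0,3C_1]$.
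\end{proof}

\subsection{Proof of Theorem \ref{main}}

Item (1) is Proposition \ref{ncp}. Let $\gamma$ be the Busemann asymptote of $\sigma$ issuing from $z_{3C_1}$.

\medskip
\emph{Step 1: $\gamma$ keeps its offset.}
The segment $\sigma^N$ is a companion, with initial momentum $p_*+1/K$. By Lemma \ref{continuation}, the segment from $z_{3C_1}$ to the final point of $\sigma^N$ is a companion for every $N>k_1$. These segments converge to $\gamma$, by Theorem \ref{standard}. As in the proof of Lemma \ref{continuation}, $\gamma$ is therefore an admissible ray parallel to $\sigma$. It inherits from Lemma \ref{apriori} the bounds
\begin{equation}\label{limit}
|h_k|\leq4C_1\ \text{ for all }k,\qquad \mu_k\geq-D_k^{-1/2}\ \text{ for all }k\in\cS .
\end{equation}

Suppose that $\mu_k<-4E_k$ for some $k\in\cS$. By \eqref{mu}, $\mu_l\leq\mu_k/4<0$ for all $l\geq k$. This contradicts \eqref{limit} for large $l\in\cS$. So $\gamma$ is steady, by (S2). Since $h_0=3C_1$, Corollary \ref{offset} gives
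\begin{equation}\label{far}
h_k\geq2C_1\quad\text{along $\gamma$, for all }k.
\end{equation}

\medskip
\emph{Step 2: $\sigma$ is not a Busemann asymptote of $\gamma$.}
By Step 1, the first $N$ steps of $\gamma$ form a companion for every $N>k_1$. Let $z'_N$ be its final point, and let $p^N$ be the initial $x$-momentum of the segment from $z_0=\sigma(0)$ to $z'_N$.

If $p^N<p_*+2/K$, this segment is a companion, by Lemma \ref{continuation}. It has $h_0=0$, and $h_N\geq2C_1$ by \eqref{far}. This contradicts Corollary \ref{offset}. So $p^N\geq p_*+2/K$ for every $N>k_1$.

Let $\sigma'$ be the Busemann asymptote of $\gamma$ issuing from $\sigma(0)$. By Theorem \ref{standard}, its initial $x$-momentum is at least $p_*+2/K$. That of $\sigma$ is $p_*+1/K$. Hence $\sigma'\neq\sigma$.

\medskip
\emph{Step 3: conclusion.}
The ray $\gamma$ is an asymptote of $\sigma$, while $\sigma$ is not an asymptote of $\gamma$. So the relation is not symmetric. The ray $\sigma'$ is an asymptote of $\gamma$ but not of $\sigma$, so the relation is not transitive.

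Let $\theta=\dot\sigma(0)$. Let $\eta$ be the velocity of the complete geodesic $\gamma$ at the point where $b^\theta$ vanishes. Then $\eta\in\Fs(\theta)$. The function $b^\eta$ differs from the Busemann function of $\gamma$ by a constant, so $-\nabla b^\eta(\sigma(0))=\dot\sigma'(0)\neq\theta$. Thus $\theta\notin\Fs(\eta)$. The sets $\Fs(\theta)$ and $\Fs(\eta)$ are different and both contain $\eta$.

For $n>3$, take the Riemannian product of $(M,g_\eps)$ with a flat torus of dimension $n-3$. It has no conjugate points, and it has nonpositive curvature for $\eps=0$. The Busemann function of a vector tangent to the first factor is the pullback of its Busemann function on $\tilde M$. So the same $\theta$ and $\eta$ work. \qed

\begin{remark}
The projections of the stable sets to $T_1M$ cannot be the leaves of a topological foliation of dimension $n-1$ either. Each $\Fs(\theta)$ is a connected, properly embedded $(n-1)$-manifold. By invariance of domain it would be open and closed in a leaf of the lifted foliation, hence equal to that leaf. The stable sets would then form a partition.
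\end{remark}

\subsection{Proof of Theorem \ref{main2}}

As above, it suffices to treat $n=3$. Write $b^\sigma,b^\gamma$ for the Busemann functions of the two rays, and put $z=\gamma(0)$.

For (1), let $\eta_t$ be the initial vector of the segment from $z$ to $\sigma(t)$. Then $\eta_t\to\dot\gamma(0)$, and
$$b^{\eta_t}\leq d(\cdot,\sigma(t))-d(z,\sigma(t)).$$
If $b^{\eta_t}$ converged pointwise to $b^\gamma$, we would get $b^\gamma\leq b^\sigma-b^\sigma(z)$. The reverse inequality holds because $b^\sigma$ is $1$-Lipschitz and decreases at unit rate along $\gamma$. So $b^\gamma-b^\sigma$ would be constant, contrary to Step 2.

For (2), suppose that the ray $\gamma$ lies in a bounded neighborhood of $\sigma$. The function $b^\sigma$ decreases at unit rate along both rays, so $d(\gamma(t),\sigma(t))\leq R$ for some $R$ and all $t\geq0$.

Let $k\notin\cS$ be large, and let $t_k,\bar t_k$ be the times at which $\gamma$ and $\sigma$ begin their $k$-th passage. By \eqref{limit}, the two entry points are at distance at most $4C_1|D_k|+O(1)$. Since $K$ is large and geodesics minimize,
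$$|t_k-\bar t_k|\leq R+4C_1|D_k|+O(1)<\tfrac14K|D_k| .$$
So at time $\max(t_k,\bar t_k)$ both rays are in the same neck, one of them at its entry point, and they are at distance at most $R$. The stabilizer of a neck acts cocompactly on it and properly on $\tilde M$. Hence the coordinates of these two points differ by a bounded amount, independently of $k$.

The $y$-coordinates of the entry points differ by at most $L$, and $\dot y\geq p_*/2$ along both passages. It follows that $|t_k-\bar t_k|$ is bounded. Comparing the $x$-coordinates then shows that $X_k$ is bounded. But $|X_k|\geq2C_1|D_k|$ by \eqref{far}. This contradiction shows that $\gamma$ and $\sigma$ are at infinite Hausdorff distance. The remaining assertions follow from Section 2.2. \qed

\end{document}
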